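# Subgroups of exponential index in braid groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe all subgroups of the braid group $B_n$ of index at most $C^n$, for any fixed $C$ and large $n$. A subgroup with no small orbit on the strands contains the commutator subgroup of a Hurwitz stabiliser for a rack of bounded order, and is contained in a bounded extension of that stabiliser. An arbitrary subgroup has a similar description modulo a braid group on few strands. The main ingredients are a Ramsey argument which produces many interchangeable strands, a reconstruction of a rack from these strands, and a Conway–Parker theorem for stabilisers.

## 1. Introduction

Let $B_n$ be the braid group on $n$ strands. A conjugacy class of subgroups of index $d$ corresponds to a transitive action on $d$ points, or to a connected $d$-sheeted cover of the space of monic squarefree polynomials of degree $n$. The problem of classifying these goes back to Artin [Art47], who solved it for $d=n$.

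Lin [Lin04] extended the classification to $d\le 2n$ for $n>6$, and Matei–Suciu [MS05] deduced the corresponding subgroup counts. Ferman–Nowik–Schwartz–Teicher [FNST08] constructed actions whose degree is a multiple of $n$ and classified some of them under extra hypotheses. For normal subgroups, Kolay [Kol23] showed that every quotient of order less than $n!$ is cyclic when $n\ge5$. We know of no general description in the literature beyond index $2n$.

The goal of this paper is to give such a description up to index $C^n$. In this range non-abelian Hurwitz spaces provide many examples. We show that they account for essentially all of them.

We begin with a special case. A *rack* is a set $Y$ with an operation $\triangleright$ such that each map $L_a\colon a'\mapsto a\triangleright a'$ is an automorphism of $(Y,\triangleright)$. An example is a union of conjugacy classes in a group. The Hurwitz action of $B_n$ on $Y^n$ is
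$$\sigma_i(\dots,y_i,y_{i+1},\dots)=(\dots,y_i\triangleright y_{i+1},y_i,\dots).$$
A tuple $y$ is *generating* if no proper subrack contains its entries. Let $\Gamma_y$ be the stabiliser of $y$ and let $\Gamma_{[y]}$ be the stabiliser of its $\operatorname{Aut}(Y)$-orbit.

**Theorem 1.1.** *Let $C>1$ and $0<\varepsilon<1$. There is an $N$ such that the following holds for $n\ge N$. Let $\Gamma\subset B_n$ have index at most $C^n$, and assume that all its orbits on the strands have size at least $\varepsilon n$. Then there are a rack $Y$ with $|Y|\le N$ and a generating tuple $y\in Y^n$ such that*
$$[\Gamma_y,\Gamma_y]\subset\Gamma\subset\Gamma_{[y]}.$$
*Moreover, $[\Gamma_y,\Gamma_y]$ is perfect.*

The main content is the first inclusion. It says that the cover defined by $\Gamma$ is dominated by an abelian cover of a Hurwitz space of bounded level. This gives uniform information about $\Gamma$ itself.

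**Corollary 1.2.** *For each $C>1$ there is an $N$ such that the following holds for $n\ge N$ and $d\le C^n$. There are at most $N$ conjugacy classes of subgroups $\Gamma\subset B_n$ of index $d$ which permute the strands primitively. Each has $H_1(\Gamma,\mathbb Z)\cong\mathbb Z\oplus A$ with $|A|\le N$.*

### 1.1. Finer results

The hypothesis on orbits cannot simply be dropped, since any subgroup of index at most $2^n$ in the pure braid group on three strands pulls back to a subgroup of exponential index. Our main theorem has no such hypothesis. It shows that a small set of exceptional strands is the only further phenomenon.

Fix $e\ge2$. For a set $T$ of $e+1$ strands let $\delta_T$ be the braid which performs $\sigma_1\cdots\sigma_e$ on $T$, above all other strands. The *components* of a rack are the orbits of the group generated by the $L_a$. Let $Z\subset Y$ be a union of components such that $\sigma_1\cdots\sigma_e$ fixes $(a,\dots,a)$ for all $a\in Z$. We define $E(y,Z)$ as the normal subgroup of $\Gamma_y$ generated by the $\delta_T\delta_{T'}^{-1}$ for which $y$ is constant on $T\cup T'$ with value in $Z$.

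**Theorem 1.3.** *Let $C>1$ and $0<\varepsilon<1$. There are $e$ and $N$ such that the following holds for $n\ge N$. Let $\Gamma\subset B_n$ be any subgroup of index at most $C^n$. After conjugating $\Gamma$, there are a rack $Y$ with $|Y|\le N$, a subset $Z$ as above and a generating tuple $y\in Y^n$ such that*
$$E(y,Z)\subset\Gamma\subset\Gamma_{[y]},$$
*and the following hold.*

1. *The number $s$ of entries of $y$ outside $Z$ is less than $\varepsilon n$, and their positions lie in $\Gamma$-orbits of size less than $\varepsilon n$.*
2. *We have $\Gamma_y=E(y,Z)\cdot(\Gamma_y\cap B_m)$ for some $m\le s+N$.*
3. *If $s=0$, then $E(y,Z)=[\Gamma_y,\Gamma_y]$ and this group is perfect.*

Theorem 1.1 is the case $s=0$.

**Remark 1.4.** One cannot replace $\delta_T$ by a half twist. Take $Y=\mathbb Z/e$ with $a\triangleright a'=a'+1$. Then $\sigma_1^2\sigma_2^{-2}$ adds $(1,0,-1,0,\dots,0)$ to every tuple, so no $\Gamma_y$ contains a conjugate of $[B_3,B_3]$.

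### 1.2. Structure of the argument

Put $X=B_n/\Gamma$. We call a set of strands *good* for $x\in X$ if the braids $\delta_T$ supported on it all act alike. Good sets behave like sets of strands of one colour, as we show in §2. The proof then has three steps.

1. Show that good sets of linear size exist (§4).
2. Remove a few strands so that only boundedly many inequivalent large good sets can occur together (§6).
3. Build a rack from these sets and put the removed strands back (§5).

The first step adapts the model-theoretic argument that an indiscernible sequence which is not symmetric has factorially many types. It also uses a commutator trick in the style of Bochert.

The last step rests on a generation theorem for $\Gamma_y$ (§3), which we prove by letting $\Gamma_y$ act on a connected graph, as is usual for mapping class groups. For transpositions in a symmetric group, generators were found by Mulazzani–Piergallini [MP01].

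Apart from Ramsey's theorem and elementary facts on braids, we use three results.

- For $r\ge5$, a non-cyclic quotient of $B_r$ has order at least $r!$ [Kol23, Thm. 1].
- For $r\ge5$, the group $[B_r,B_r]$ is perfect [GL69].
- If the finite rack $Y$ has one component, then $H_1(\Gamma_w,\mathbb Q)\cong\mathbb Q$ for all sufficiently long generating tuples $w$ [LL25, Thm. 1.4.6]. This is needed only for Corollary 1.2.

### 1.3. Possible extensions

We give no bound for $N$. It would be interesting to know how fast $C$ may grow with $n$. Theorem 1.1 fails at index $(n-1)!$, as the preimage of a transitive cyclic subgroup of $S_n$ shows. One may also ask for the higher homology of $\Gamma$. This would require a version of [LL25] with coefficients in characters of $\Gamma_y$.

### 1.4. Notations and conventions

Braids act on the left and are composed from right to left. In $\sigma_i$ the strand starting at position $i$ passes over. The subgroup $B_k\subset B_n$ uses the first $k$ positions. All $B_n$-sets are finite.

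The *span* of a set of positions is the smallest interval containing it. We call the entries of a tuple *colours* and write $a^j$ for $j$ copies of $a$. We write $w\sim w'$ for tuples in the same braid orbit. A strand keeps its colour when it passes over another.

## 2. Good sets

### 2.1. Moving strands

Let $S$ be a set of $j$ positions. Let $u_S$ be the braid which moves $S$ to the last $j$ positions, over the other strands and with no further crossings. Define $\iota_S\colon B_j\to B_n$ by $\iota_S(\alpha)=u_S^{-1}\hat\alpha u_S$, where $\hat\alpha$ is $\alpha$ placed on the last $j$ positions. Its image $B_S$ is supported in the span of $S$.

For a point $x$ of a $B_n$-set, the *type* of $S$ is the orbit $\operatorname{tp}(x,S)=B_{n-j}u_Sx$. The group $B_j$ acts on types through the last $j$ positions. The subgroup $\{\alpha\in B_j:\iota_S(\alpha)x=x\}$ depends only on the type.

We use three rules.

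**(R1)** Suppose that in $\beta$ the strands starting in $S$ pass over all other strands they meet, end in $S'$, and form the braid $\beta_S$ among themselves. Then
$$\operatorname{tp}(\beta x,S')=\beta_S\operatorname{tp}(x,S),\qquad \beta\iota_S(\alpha)\beta^{-1}=\iota_{S'}(\beta_S\alpha\beta_S^{-1}).$$
Indeed, in $u_{S'}\beta u_S^{-1}$ the last $j$ strands lie above the others, so this braid is in $B_{n-j}\times B_j$.

**(R2)** Suppose that an interval travels in $\beta$ as a *cable*, that is, as parallel copies of one strand. Then $\beta$ conjugates $\iota_S$ to $\iota_{S'}$ for each subset $S$ of the interval and its translate $S'$.

**(R3)** Call a braid *layered* if at each crossing the strand which started further left is on top. A layered braid is determined by its permutation. It can thus be drawn so that only inverted pairs of strands cross.

### 2.2. Classes

Fix $e\ge2$ and put $b_0=(e+1)^3$ and $b=4eb_0$. For $|T|=e+1$ we have $\delta_T=\iota_T(\sigma_1\cdots\sigma_e)$. Let $\Lambda_S$ be the group generated by the $\delta_T$ with $T\subset S$.

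Let $|U|=e+1$ and let $p<p'$ be consecutive elements of $U$. In $\delta_U$ the strand from $p$ to $p'$ passes over all strands it meets. Suppose that a set $T$ meets the span of $U$ only in $p$, and put $T'=(T\setminus\{p\})\cup\{p'\}$. Then (R1) gives
$$\delta_U\,\iota_T\,\delta_U^{-1}=\iota_{T'},\qquad \operatorname{tp}(\delta_Ux,T')=\operatorname{tp}(x,T).\tag{2.1}$$

**Definition 2.1.** A set $S$ is *good* for $x$ if all $\delta_T$ with $T\subset S$ induce the same permutation of the orbit $\Lambda_Sx$.

Goodness depends only on the stabiliser of $x$ in $B_S$, so it is transported by (R2), and by (R1) when $\beta_S=1$. It passes to subsets and to the other points of $\Lambda_Sx$. It persists when $e$ is replaced by a multiple.

**Lemma 2.2.** *Let $m\ge b$ be a multiple of $e$ and put $\Lambda=\Lambda_{[1,m]}$.*

1. *All $\delta_T$ with $T\subset[1,m]$ are conjugate in $\Lambda$, and those with $T$ an interval generate $\Lambda$.*
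2. *Let $\Theta\subset\Lambda$ be the image of $B_{m/e}$ under $e$-fold cabling. If a homomorphism $\phi$ on $\Lambda$ has $\phi(\Theta)$ abelian, then $\phi(\delta_T)$ is independent of $T$.*

*Proof.* Use (2.1) with $U$ an interval. It moves an element of $T$ one step to the right whenever the next $e$ positions are vacant, and similarly to the left.

The complement of $T$ contains an interval of length $2e(e+1)$. Move the elements beyond this interval as far left as possible, nearest first. The last $e(e+1)$ positions are then vacant. Now move all elements as far right as possible, last first. The result is $\{m+1-je:1\le j\le e+1\}$, whatever $T$ was. This proves (1).

Each generator $\theta_i$ of $\Theta$ is a product of $e$ braids $\delta_T$, so indeed $\Theta\subset\Lambda$. In (2) the $\theta_i$ all have the same image. Each $\delta_{[l,l+e]}$ commutes with some $\theta_i$ and is conjugate under $\Theta$ to its translate by $e$. So its image depends only on $l$ modulo $e$. Any two residues are represented by disjoint intervals. Hence $\phi(\Lambda)$ is abelian, and we conclude by (1). ∎

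**Lemma 2.3.** *Let $A$ be good for $x$ with $|A|\ge b_0$, and let $p,p'\in A$. If $T$ meets the span of $A$ only in $p$, then $T$ and $(T\setminus\{p\})\cup\{p'\}$ have the same type. Moreover, some element of $\Lambda_A$ fixes $x$ and takes position $p$ to $p'$.*

*Proof.* We may assume that $p<p'$ are consecutive in $A$. Choose subsets $U,U'\subset A$ of size $e+1$, with $p,p'\in U$ and with $U'$ strictly on one side of $p'$. Then $\delta_{U'}^{-1}\delta_U$ fixes $x$. The braid $\delta_{U'}$ does not touch $T'$, so (2.1) gives the result. ∎

**Lemma 2.4.** *Let $S$ and $S'$ be good for $x$. Then $S\cup S'$ is good in each of the following cases.*

1. *$|S\cap S'|\ge b_0$.*
2. *$S\cap S'\neq\emptyset$ and $|S|,|S'|\ge b$.*

*Proof.* (1) The group $G=\langle\Lambda_S,\Lambda_{S'}\rangle$ acts on $\Lambda_Sx=\Lambda_{S'}x$ through a cyclic group. It suffices to show that each $\delta_T$ with $T\subset S\cup S'$ is $G$-conjugate to some $\delta_{T'}$ with $T'\subset S\cap S'$.

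One of the at most $e+2$ gaps of $T$ contains $e(e+1)$ elements of $S\cap S'$. Split these into $e+1$ consecutive groups of size $e$, and match the groups in order with the elements of $T$. Treat the elements $p\in T$ on each side of the gap, nearest first. The union $U$ of $p$ and its group lies in $S$ or in $S'$. By (2.1), conjugation by $\delta_U^{\pm1}$ moves $p$ into its group.

(2) Let $p\in S\cap S'$. Each set has $2b_0$ elements on one side of $p$. After possibly exchanging $S$ and $S'$, we can therefore choose $A\subset S\setminus\{p\}$ and $A'\subset S'$ of size $b_0$ such that $A'$ avoids the span of $A\cup\{p\}$. By Lemma 2.3, the set $\{q\}\cup A'$ is good for all $q\in A$. By (1), the sets $A\cup A'$, $S\cup A'$ and $S\cup S'$ are good in turn. ∎

A *class* of $x$ is a maximal good set of size at least $b$. By Lemma 2.4, distinct classes are disjoint.

## 3. Hurwitz stabilisers

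Fix a finite rack $Y$ and put $f=|Y|!$. A *bundle* is a word $a^f$. It can pass over any strand without changing the colour of that strand.

Consider a tuple $(w,a^f)$. Let $P_i$ be the braid which moves the bundle left over the strands after $w_i$, then under $w_i$, and then back over all these strands. We call it a *push*. It takes $(w,a^f)$ to $(w,(w_i\triangleright a)^f)$. If $w$ is generating, pushes can change $a$ into any colour of its component.

### 3.1. Orbits

The next lemma is the usual Conway–Parker argument [FV91, Woo21], in the module formulation of [EVW16]. Stabilisation in only some of the components is also studied in [LL25] and [San25, §3.2].

**Lemma 3.1.** *There is a $K_0$ such that the following holds. Let $y$ be a generating tuple with at least $K_0$ entries in the component of $a$.*

1. *There is a generating $w$ with $y\sim(w,a)$.*
2. *If $y'$ is generating and $(y,a)\sim(y',a)$, then $y\sim y'$.*

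*Proof.* (1) Some colour of the component occurs more than $f$ times. Move $f$ occurrences other than the first to the end. The remaining word is generating, so pushes change the bundle into $a^f$.

(2) Let $V$ be the $\mathbb Q$-vector space spanned by the orbits of generating tuples of all lengths. Appending $a^f$ defines commuting operators $t_a$, which depend only on the component of $a$. By the argument for (1), $V$ is finitely generated over $\mathbb Q[t_a:a\in Y]$. Hence so is $\ker t_a$.

Grade $V$ by the number of entries in the component of $a$. The operators which raise this degree kill $\ker t_a$, so the kernel lies in bounded degree. It contains $[y]-[y']$. ∎

By (1), we may make $y$ end with any prescribed word of bounded length, provided that the components involved have enough entries.

### 3.2. Generators

**Proposition 3.2.** *There is a $K_1$ such that the following holds. Let $y\in Y^n$ be generating, with at least $K_1$ entries in the component $\mathfrak c$ of $a$, and put $z=(y,a)$. Let $T\ni n+1$ be a set of $e+1$ positions of colour $a$ with $\delta_Tz=z$. Then $\Gamma_z=\langle\Gamma_y,\delta_T\rangle$.*

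*Proof.* Define a graph as follows. Its vertices are the cosets $B_n\beta\subset B_{n+1}$ with $\beta z=(w,a)$ and $w$ generating. Join $B_n\beta$ to $B_n\sigma_n\beta$ whenever $\beta z=(w,a,a)$ with $w$ generating.

By Lemma 3.1(2), the right action of $\Gamma_z$ is transitive on vertices and on edges. The vertex $B_n$ has stabiliser $\Gamma_y$. Let $p$ be the second largest element of $T$. The edge given by $\beta=u_{\{p,n+1\}}$ joins $B_n$ to $B_nu_{\{p\}}=B_n\delta_T$. It therefore suffices to prove that the graph is connected.

*Step 1.* Let $I$ be a final interval of length at most $3f$ and let $\gamma\in B_I$. Suppose that $\beta z$ and $\gamma\beta z$ end in $a$, and that the word before $I$ is generating. We claim that $B_n\beta$ and $B_n\gamma\beta$ are connected.

By Lemma 3.1 we may assume that the position $p$ just before $I$ has colour $a$ and is preceded by a generating word. Then $B_nu_{\{p\}}\beta=B_nu_{\{p\}}\gamma\beta$ is a common neighbour.

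*Step 2.* Let $H$ be the group of braids in which the last $f$ strands travel as a cable and return to their place. Then $H=B_{n+1-f}F$, where $F$ is generated by the pushes. Suppose that $\beta z=(w,a^f)$ with $w$ generating. We claim that the vertices $B_nh\beta$, for $h\in H$ with $h\beta z$ ending in $a^f$, are all connected.

We may assume that $w=(w_0,a^f,a^f)$ with $w_0$ generating, and that $h$ lies in the stabiliser $F_a\subset F$ of $\beta z$. The pushes around $w_0$ generate a subgroup $F_0$ which is transitive on $\mathfrak c$. By Schreier's lemma, $F_a$ is generated by elements $r'P_ir$ with $r,r'\in F_0$. It suffices to treat such a generator $h$.

One of the two bundles at the end of $w$, say $J$, does not contain $i$. Let $v$ move $J$ to the end, under the strands on its right. It changes no colours, and $vhv^{-1}\in B_{n+1-f}$ by (R1). Step 1 connects $B_n\beta$ to $B_nv\beta$, and $B_nh\beta$ to $B_nvh\beta=B_nv\beta$. This proves the claim.

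Thus each $\beta$ with $\beta z=(w,a'^f)$, where $a'\in\mathfrak c$ and $w$ is generating, determines a connected component $\kappa(\beta)$ of the graph. It depends only on $H\beta$.

*Step 3.* Let $g\in B_{n+1}$. Call an interval *full* if some colour of $\mathfrak c$ occurs $f+1$ times in it in the tuple $gz$, and it is minimal with this property. Let $S$ be the set of the last $f$ of these occurrences. Then $\kappa(u_Sg)$ is defined.

Suppose that $S_1$ and $S_2$ come from disjoint full intervals, with $S_1$ on the left. Put $\beta=u_{S_1\cup S_2}g$. Then $\beta z=(w,a_1^f,a_2^f)$ with $w$ generating. Let $\theta$ move the first bundle over the second. By (R1) we have $H\beta=Hu_{S_2}g$ and $H\theta\beta=Hu_{S_1}g$.

Push both bundles around strands of $w$ until they have colour $a$. The braid $h$ which does this lies in $H\cap\theta^{-1}H\theta$. Step 1 connects $B_nh\beta$ to $B_n\theta h\beta$. Hence $\kappa(u_{S_1}g)=\kappa(u_{S_2}g)$.

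A full interval has at most $f|\mathfrak c|+1$ entries in $\mathfrak c$. For $K_1$ large, any two full intervals are therefore disjoint from a third. So $\kappa(u_Sg)$ depends only on $g$. It is the same for $g$ and $\sigma_ig$, because some full interval avoids $i$ and $i+1$. It is thus constant.

Finally, every vertex has a representative $g$ with $gz$ ending in $a^{f+1}$, so it lies in this component. ∎

**Corollary 3.3.** *Let $Z\subset Y$ be as in §1.1. There is a $K_2=K_2(Y,e)$ such that the following holds. Every generating tuple with at least $K_2$ entries in each component of $Z$ is equivalent to a tuple $y$ with these properties.*

1. *Each colour of $Z$ occurs at least $b$ times.*
2. *$\Gamma_y=E(y,Z)(\Gamma_y\cap B_m)$ with $m\le s+K_2|Y|$, where $s$ is the number of entries outside $Z$.*
3. *If $Z=Y$, then $E(y,Z)=[\Gamma_y,\Gamma_y]$ and this group is perfect.*

*Proof.* Let $\ell\ge\max(K_1,b)$ be a multiple of $f$, and let $\rho$ be the concatenation of the words $a^\ell$ for $a\in Z$. It passes over strands without changing their colours. By Lemma 3.1 we can take $y=(\rho,\rho,w,w')$, where $w$ is generating with $K_0$ entries in each component of $Z$, and $w'$ has entries in $Z$.

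Let $m$ be the length of $(\rho,\rho,w)$. By Proposition 3.2, the group $\Gamma_y$ is generated by $\Gamma_y\cap B_m$ and braids $\delta_T$ with $T$ of one colour in $Z$. Modulo $E=E(y,Z)$ we may take $T$ inside the first copy of $\rho$. This proves (1) and (2).

If $Z=Y$, then $\rho$ is generating, and the same argument gives $\Gamma_y=E\Gamma_\rho$. The braid which swaps the two copies of $\rho$ lies in $\Gamma_y$. It conjugates $\Gamma_\rho$ to a subgroup commuting with $\Gamma_\rho$. So $\Gamma_y/E$ is abelian.

For $r\ge5$, every metabelian quotient of $B_r$ is abelian. Lemma 2.2(2), applied to sets of $b$ strands of one colour, shows that $E$ lies in the second derived subgroup of $\Gamma_y$. This proves (3). ∎

## 4. Existence of good sets

**Proposition 4.1.** *For each $C>1$ there are $e$ and $c>0$ such that, for large $n$, every transitive $B_n$-set of size at most $C^n$ has a point with a good set of size at least $cn$.*

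We may assume that $C$ is an integer. Call a $B_k$-orbit $\Omega$ *$D$-spread* if for all $j$ every $B_{k-j}$-orbit in $\Omega$ has size at least $D^{-j}|\Omega|$. Then there are at most $D^j$ types of $j$-element sets.

**Lemma 4.2.** *Let $D\ge2$ be an integer, let $e=(D^2)!$, and let $m\ge b$ be a multiple of $e$. If $k$ is large, every $D$-spread $B_k$-orbit has a type of $m$-element sets which is fixed by $\Lambda_{[1,m]}$.*

*Proof.* Put $h=4m+2D^2+2$ and fix a point. By Ramsey's theorem there is a set of $h$ positions such that, for each $j$, all its $j$-element subsets have the same type $\tau_j$.

Put $v_i=\sigma_1\cdots\sigma_{i-1}\in B_{j+1}$. Consider the map from $(j+1)$-types to $j$-types which forgets the first strand. It is equivariant for $B_j$ acting on the other strands, and it sends each $v_i\tau_{j+1}$ to $\tau_j$ by (R1). Hence
$$|B_{j+1}\tau_{j+1}|\ge|B_j\tau_j|\cdot\#\{v_i\tau_{j+1}:1\le i\le j+1\}.$$
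As $|B_h\tau_h|\le D^h$, the last factor is at most $D^2$ for some $j\ge h/2$.

So there are $i<i'$ in $[m+1,m+1+D^2]$ such that $v_i^{-1}v_{i'}=\sigma_i\cdots\sigma_{i'-1}$ fixes $\tau_{j+1}$. Put $d=i'-i$. Restricting to the intervals of length $m$ which contain $[i,i']$, we find that every $\sigma_l\cdots\sigma_{l+d-1}\in B_m$ fixes $\tau_m$. Since $d$ divides $e$, Lemma 2.2(1) finishes the proof. ∎

**Lemma 4.3.** *For each $C$ there is an $e$ such that, for large $n$, every transitive $B_n$-set of size at most $C^n$ has a point with a good set of size $b+1$.*

*Proof.* Put $D=C^2$ and $e=(D^2)!$. Choose a multiple $m>b$ of $e$ with $(m/e)!>C^{4m}$.

Start with $k=n$ and the whole set. Repeat the following while $k$ is large enough for Lemma 4.2.

- If the current $B_k$-orbit is not $D$-spread, pass to a $B_{k-j}$-orbit which is smaller by a factor more than $D^j$.
- Otherwise pass to a $B_{k-m}$-orbit preserved by $\Lambda_I$, where $I=[k-m+1,k]$, and record $I$.

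Steps of the first kind remove at most $n/2$ strands in total. So we record intervals $I_1,\dots,I_r$, from right to left, with $r\ge n/(4m)$. Let $x$ be a point of the final orbit.

Let $H_t\subset\Lambda_{I_t}$ be the stabiliser of the orbit $\Lambda_{I_1}\cdots\Lambda_{I_{t-1}}x$. Then
$$\prod_t[\Lambda_{I_t}:H_t]=|\Lambda_{I_1}\cdots\Lambda_{I_r}x|\le C^n.$$
Choose $t$ with $[\Lambda_{I_t}:H_t]\le C^{4m}$.

For $g\in\Lambda_{I_t}$ we have $gx=\lambda x$ with $\lambda$ supported to the left of $I_t$. It follows that the stabiliser of $x$ in $\Lambda_{I_t}$ is normal. Let $G$ be the quotient. For $h\in H_t$ we have $hx=\mu x$ with $\mu$ supported to the right of $I_t$. Thus
$$ghx=\mu\lambda x=\lambda\mu x=hgx.$$
So the centre of $G$ has index at most $C^{4m}$.

By Kolay's theorem, the cabled braid group $\Theta$ on $I_t$ has cyclic image modulo this centre. Its image in $G$ is therefore abelian. By Lemma 2.2(2), $I_t$ is good for $x$. ∎

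*Proof of Proposition 4.1.* Put $D=C^2$. Steps of the first kind lead to a $D$-spread $B_k$-orbit $\Omega$ with $k\ge n/2$ and $|\Omega|\le(C^2)^k$. Apply Lemma 4.3 to $\Omega$, with $C^2$ in place of $C$.

Goodness depends only on the type. So each set of $b+1$ positions is good for a proportion at least $D^{-b-1}$ of the points of $\Omega$. By double counting, for some point some set of $b$ positions lies in at least $D^{-b-1}(k-b)$ good sets of size $b+1$. Their union is good by Lemma 2.4. ∎

## 5. Colourings

Fix $e$ and an integer $M$. In this section $K=K(e,M)$ is a constant which is large compared with $b$, with $M$, and with the constants of §3 for all racks of order at most $(M+M!)^2$.

**Definition 5.1.** Let $Y$ be a rack with $|Y|\le M+M!$. Let $Z\subset Y$ be as in §1.1 with $1\le|Z|\le M$. Let $y\in Y^n$ be generating, with at least $K$ entries in each component of $Z$.

We say that $(Y,Z,y)$ *governs* $x$ if the following holds for all $\beta\in B_n$: every set of at least $b$ positions on which $\beta y$ is constant with value in $Z$ is good for $\beta x$. The *bulk* is the set of positions with colour in $Z$.

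In this case $\beta y$ governs $\beta x$, so we may speak of a governed orbit.

### 5.1. Frames

Let $P,Q,R$ be consecutive intervals, in this order, ending at $n$. Call the positions before $P$ *free*. Let $Z$ be a non-empty set of at most $M$ classes of $x$ which cover $P\cup Q\cup R$. Assume that each $z\in Z$ has at least $b$ free positions and at least $b$ positions in each of $P,Q,R$. Write $Q_z=Q\cap z$ and $R_z=R\cap z$.

Let $x'$ be obtained from $x$ by a braid supported before $R$. A position $q$ before $R$ has *label* $z$ in $x'$ if $\{q\}\cup R_z$ is good. By Lemma 2.4 it has at most one label.

For $p<q$, to *test $q$ against $p$* is to move $q$ left, over the intermediate strands and then under $p$, and to read its label if it has one. By (R1) the outcome depends only on the type of $\{p,q\}\cup R$.

Suppose that $x'$ is obtained by a braid supported before $Q$, that $p$ lies before $Q$, and that $q$ has label $z$. Apply Lemma 2.3 with $A=\{q\}\cup Q_z$. It shows that the outcome is the same as for any strand of $Q_z$. We say that $p$ *acts by* $\pi\colon Z\to Z$ if this outcome is $\pi(z)$ for all $z$.

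**Definition 5.2.** The data $(P,Q,R,Z)$ form a *frame* for $x$ if the following hold.

1. Each free position $p$ acts by some map $\pi_p$.
2. Each non-empty subset of $Z$ stable under all $\pi_p$ covers at least $K$ positions, of which at least $K/2$ are free.

We make $Y_Z=(Z\sqcup\{*\})\times\operatorname{Sym}(Z)$ into a rack by
$$(z,\pi)\triangleright(z',\pi')=(\pi z',\pi\pi'\pi^{-1}),\qquad\text{where }\pi*=*.$$

**Proposition 5.3.** *If $x$ has a frame, then it is governed by a triple $(Y,Z,y)$ whose bulk is the union of the classes of the frame. Moreover:*

1. *$Y$ is a subrack of $Y_Z$. The first coordinate identifies the bulk colours with $Z$ and equals $*$ on all other colours.*
2. *For $\beta$ supported on the free positions, bulk positions with different colours in $\beta y$ lie in different classes of $\beta x$.*

*Proof.* Each $\pi_p$ is injective. Indeed, suppose that $\pi_pz=\pi_pz'$. Gather $Q_z\cup Q_{z'}$ next to $p$, over the other strands, and pass it under $p$ as a cable. All its strands then have the same label, so they form a good set. By (R2) and (R1) this set was good for $x$, so $z=z'$.

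Colour each free $p$ by its label, or by $*$ if it has none, together with $\pi_p$. Call the resulting tuple $y^\circ$. We say that a colouring of the free positions is *correct* for a point if each position acts by its second coordinate, and has its first coordinate as label unless this is $*$.

*Step 1. Correctness is preserved by free braids.* All orbits are finite, so it suffices to treat $\sigma_p$. By (R1), only the strand which passes under can change its label or its action. Its label changes by $\pi_p$. We must show that it acts by $\pi_p\pi_{p+1}\pi_p^{-1}$.

Given $z$, move a strand of $P$ with label $\pi_p^{-1}z$ to position $p+2$, over the others. Call the new point $x_1$. In $\sigma_{p+1}\sigma_px_1$ this strand is at position $p+1$ and has label $z$. So the outcome we want is the label at position $p$ of
$$\sigma_p\sigma_{p+1}\sigma_px_1=\sigma_{p+1}\sigma_p\sigma_{p+1}x_1.$$
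The right side shows that this label is $\pi_p\pi_{p+1}\pi_p^{-1}z$.

*Step 2. The rack.* Let $Y$ be the subrack generated by $y^\circ$. If at least $b$ free positions have the same label, then they all act alike, by Lemma 2.3.

Let $O\subset Z$ be an orbit of the $\pi_p$. Some label in $O$ is carried by at least $K/(2M)$ free positions, all of one colour. The component $\mathfrak c$ of this colour maps onto $O$. By Lemma 3.1, after a free braid every colour of $\mathfrak c$ occurs at least $b$ times. Then any two entries with the same first coordinate in $O$ are equal.

Every component of $Y$ contains an entry. Hence $\mathfrak c$ is the only component over $O$, and it maps bijectively to $O$. We identify the union of these components with $Z$. In particular $|Y|\le M+M!$.

Let $T$ and $T'$ be sets of $e+1$ free positions of colour $a\in Z$ in $y^\circ$, with disjoint spans. Then $\delta_Tx=\delta_{T'}x$. Comparing labels on $T$ shows that $\sigma_1\cdots\sigma_e$ fixes $a^{e+1}$.

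Extend $y^\circ$ to $y$ by colouring each position of $P\cup Q\cup R$ by its class. Statements (1) and (2) now hold.

*Step 3. The triple governs $x$.* By Proposition 3.2, the group $\Gamma_y$ is generated by $\Gamma_{y^\circ}$ and braids $\delta_T$ with $T$ of one colour in $Z$. At each point of $\Gamma_{y^\circ}x$ the positions of any colour of $Z$ form a good set, by Step 1. So $\delta_T$ acts there like some $\delta_{T'}$ with $T'$ free and of the same colour. It follows that $\Gamma_yx=\Gamma_{y^\circ}x$.

Now let $\beta y$ have constant value $a\in Z$ on a set $S$ with $|S|\ge b$. Let $S_1\subset S$ have size $j=b_0+1$, and let $S_0$ be a set of $j$ positions of colour $a$ in $y$. Write
$$u_{S_1}\beta y=(w_1,a^j),\qquad u_{S_0}y=(w_0,a^j).$$
Both $w_i$ are generating, since their entries have only been changed by powers of $L_a$ and one of them comes from $a$. By Lemma 3.1(2) we have $w_1\sim w_0$.

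Hence $\operatorname{tp}(\beta x,S_1)=\operatorname{tp}(\gamma x,S_0)$ for some $\gamma\in\Gamma_y$. So $S_1$ is good for $\beta x$, and $S$ is good by Lemma 2.4. ∎

**Construction 5.4.** Conversely, let $(Y,Z,y)$ govern $x$. A *row* is a word consisting of $b$ copies of each colour of $Z$. Suppose that $y$ ends with three rows, and that each colour of $Z$ occurs at least $b$ times before them. By Lemma 3.1 this can be arranged by a braid.

These three rows, with the classes that meet them, form a frame. Indeed, a strand of colour $a$ tested against $p$ acquires the colour $y_p\triangleright a$. It therefore joins the strands of that colour in the last row. A stable set of classes covers all positions of some component of $Z$, and at most $3bM\le K/2$ positions are not free.

### 5.2. Extending colourings

**Lemma 5.5.** *Suppose that position $n$ lies in a class of $x$ with more than $K$ elements, and that the $B_{n-1}$-orbit of $x$ is governed. Then the $B_n$-orbit is governed, with a bulk at least as large.*

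*Proof.* Let $y$ govern $x$ for $B_{n-1}$. The class contains $b+1$ positions of one colour. Move the last $b$ of them, over the others, to an interval $G$ ending at $n-1$. Then $G\cup\{n\}$ is good, and the word before $G$ is generating.

Braid this word so that it ends with four rows, and move the last three rows over $G$. Construction 5.4 gives a frame for the action of $B_{n-1}$.

Now move these three rows over the strand at position $n$. By (R1), this changes neither the goodness of sets nor the outcome of tests which do not involve that strand. By (R2), that strand still forms a good interval with $G$. So it acts like the strands of $G$, by Lemma 2.3. We thus have a frame for $B_n$, and Proposition 5.3 applies. ∎

**Lemma 5.6.** *Suppose that $(Y,Z,y)$ governs $x$, and that some class of $x$ meets both the bulk and its complement. Then the orbit of $x$ is governed with a strictly larger bulk.*

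*Proof.* After a braid, some good interval $S$ of length $b$ meets both sets. By Lemma 2.3, some $\gamma\in B_S$ fixes $x$ but does not preserve the bulk. Then $y'=\gamma y$ also governs $x$. It agrees with $y$ outside $S$, and the union of the two bulks is larger than either.

Regard $(y,y')$ as a generating tuple of a subrack of $Y\times Y$. For each component $\mathfrak c$ of $Z$, this subrack has a component inside $\mathfrak c\times\mathfrak c$ with at least $(K-b)/|Y|^2$ entries. That component maps onto $\mathfrak c$ under both projections.

By Lemma 3.1 we may assume that the pair ends with $b$ copies of every colour of these components, followed by a lift of three rows for $y$. Construction 5.4, applied to $y$, gives a frame. Every bulk colour of $y'$ shares $b$ positions with a bulk colour of $y$. So the classes of the frame contain both bulks, and Proposition 5.3 applies. ∎

## 6. The classification

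### 6.1. Bounding the number of classes

Let $K\ge b$. An *admissible step* from a $B_k$-orbit chooses a point for which position $k$ lies in a class with more than $K$ elements, and passes to its $B_{k-1}$-orbit. An orbit $\Omega$ is *$D$-minimal* if any $j$ successive admissible steps lead to an orbit of size at least $D^{-j}|\Omega|$.

**Lemma 6.1.** *Given integers $D$ and $e$, there are $M$ and $j_0$, independent of $K$, such that the following holds. For any point $x$ of a $D$-minimal orbit, among any $M+1$ disjoint good intervals of length more than $K+j_0$, two lie in the same class.*

*Proof.* Choose $r$ with $(D+1)^r>D^{(D+1)b+r}$, and put $j_0=(D+1)b+r$. Consider $D+1$ of the intervals, say $A_0,\dots,A_D$ from left to right.

To *extract* from an interval is to move its last strand, over the others, to the last position still in use, and then to take the admissible step. The intervals remain good, by (R1) and (R2).

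First extract $b$ strands from each of $A_D,\dots,A_0$, in this order. The strands taken from $A_l$ form an interval $R_l$. Then perform $r$ further extractions. There are $(D+1)^r$ ways to do so, and at most $D^{j_0}$ resulting orbits. So two sequences give the same orbit, and hence the same orbit at each earlier stage.

Consider the stage where they first differ. We have a point $x'=wx$ with $k'$ positions in use, and the remainders $A,A'$ of two intervals $A_i,A_{i'}$ with $i<i'$. Their last strands have the same type for $B_{k'}$. By Lemma 2.3, all strands of $A\cup A'$ have the same type for $B_{k'}$.

We claim that $A\cup A'$ is good for $x'$. Let $p$ be the last strand of $A$, and form the braids $u_S$ in $B_{k'}$. Let $v$ move a strand from position $k'$ to just before $R_i$. It passes under the strands which started to the left of $p$ in $x$, and over the others.

The braid $vu_{\{p\}}w$ is layered. In its permutation, no strand overtakes $p$ or $R_i$ from the left. By (R3) and (R1), the strand $p$ and $R_i$ form a good set for $vu_{\{p\}}x'$. This property depends only on the type of $p$, so it holds for every strand of $A\cup A'$.

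Now gather $A\cup A'$ by $u_{A\cup A'}$ and send it along $v$ as a cable. Moving one strand to the end of the cable commutes with this transport. Hence each strand of the cable forms a good set with $R_i$. By Lemma 2.4 the cable is good, and (R2) and (R1) prove the claim.

The order of the extractions matters only up to a braid on the extracted strands. We may therefore extract last from the $A_l$ with $l<i$ or $l\ge i'$. These extractions do not affect the goodness of $A\cup A'$, by (R2). So $A$ and $A_{i'}$ lie in one class of $u_Sx$, where $S$ consists of the strands extracted from the $A_l$ with $i\le l<i'$.

To our choice of $D+1$ intervals attach the following data: the $D$ intervals other than $A_{i'}$, the indices $i,i'$, and the set $S$. There are at most $\binom{M+1}{D}(D+1)^2(j_0+1)^D$ possibilities. For large $M$ this is less than $\binom{M+1}{D+1}$, so two choices have the same data.

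Their two intervals $A_{i'}$ are distinct and lie in the same class of $u_Sx$. Both are to the right of $S$. By (R2) they lie in the same class of $x$. ∎

### 6.2. Constructing a frame

We now fix the constants for Theorem 1.3, in the following order.

- Proposition 4.1 for $C^{1/\varepsilon}$ gives $e_1$ and $c_1$. Put $c=c_1\varepsilon$ and $\eta=c/3$.
- Choose an integer $D\ge C^{1/\eta}$. Proposition 4.1 for $D$ gives $e_2$. Put $e=e_1e_2$.
- Take $M$ and $j_0$ from Lemma 6.1, and $K=K(e,M)$ as in §5.

We assume that $n$ is large in terms of these constants.

**Proposition 6.2.** *Every transitive $B_n$-set $X$ with $|X|\le C^n$ is governed by a triple whose bulk misses at most $2\eta n$ positions.*

*Proof.* Starting from $X$, take sequences of $j$ admissible steps which reduce the size by a factor more than $D^j$, for as long as possible. At most $\eta n$ steps occur in total. We reach a $D$-minimal $B_k$-orbit $\Omega$. By Lemma 5.5, it suffices to govern $\Omega$ with a bulk that misses fewer than $\eta n$ positions.

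Put $r_{M+1}=4$, and let $s_{M+1}>K+j_0$ be a multiple of $e$. For $0\le m\le M$ put
$$r_m=2^Mr_{m+1}+3,\qquad s_m=r_ms_{m+1}.$$
An *$m$-array* for a point of $\Omega$ consists of $r_m$ consecutive *segments* ending at $k$. Each segment is made of $m$ good intervals of length $s_m$ in distinct classes, and all segments use the same $m$ classes.

Every point has a $0$-array, and by Lemma 6.1 no point has an $(M+1)$-array. Let $m$ be maximal such that an $m$-array exists.

*Claim.* Suppose that a point of $\Omega$ ends with $r_m-3$ such segments. Then every good interval $I$ of length $s_m$ before them lies in one of their $m$ classes.

Suppose not. Cut $I$ into $r_m-3$ pieces whose lengths are positive multiples of $s_{m+1}$. Move the pieces over the other strands so that one piece stands just before each segment.

Each segment travels as a cable, so its intervals remain in distinct classes. Let $A$ be one of these intervals. The strands of $I\cup A$ pass over all other strands they meet. The braid they form lies in $\Lambda_{[1,|I\cup A|]}$, because a multiple of $e$ strands pass over $A$. So $I\cup A$ is still not good, while $I$ is still good.

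Each extended segment therefore meets $m+1$ distinct classes. By Lemma 6.1, at most $M$ classes occur altogether. So $r_{m+1}$ extended segments use the same classes. Shorten their intervals and move them to the end. This gives an $(m+1)$-array, which proves the claim.

Choose a point with an $m$-array for which the $m$ classes cover as many positions as possible. Suppose that they miss $k_1\ge\eta n$ positions. Move the classes to the end, over these positions. The $B_{k_1}$-orbit has size at most $C^n\le D^{k_1}$. By Proposition 4.1, a braid in $B_{k_1}$ produces a good interval of length $s_m$ among the first $k_1$ positions. By the claim it lies in one of the $m$ classes, contrary to our choice. So fewer than $\eta n$ positions are missed, and in particular $m\ge1$.

Let $P$ be the second segment, $Q$ the third, and $R$ the union of the remaining $r_m-3$ after them. For a free $p$, move $Q_z$ left over the intermediate strands and under $p$. It remains a good interval, so by the claim its strands have a label. Thus $p$ acts by some map. The first segment gives each class at least $K$ free positions. So we have a frame, and Proposition 5.3 applies. ∎

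### 6.3. The main theorem

*Proof of Theorem 1.3.* Put $X=B_n/\Gamma$ and let $x\in X$. Call a position *abundant* if some braid $\beta$ takes it into a class of $\beta x$ with at least $cn$ elements. The abundant positions are permuted by the stabiliser of $x$.

Any set of at least $\varepsilon n$ positions contains an abundant one: move the set to the front and apply Proposition 4.1. So fewer than $\varepsilon n$ positions are not abundant, and they lie in orbits of size less than $\varepsilon n$.

Choose a governing triple with the largest possible bulk. By Proposition 6.2, this bulk misses fewer than $cn$ positions. By Lemma 5.6, it contains all abundant positions.

The positions coloured by one component of $Z$ lie in one orbit of the stabiliser. To see this, arrange that each colour of $Z$ occurs at least $b+f$ times, with a bundle of the component at the end after a generating word. Positions of the same colour lie in one orbit by Lemma 2.3. Pushes are pure braids, and they give the bundle any colour of the component.

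Remove from $Z$ the components whose positions are not abundant. Then apply Construction 5.4 and Proposition 5.3. Each class lies in one orbit of the stabiliser. So we obtain a point $x$ and a triple $(Y,Z,y)$ as in Proposition 5.3, whose bulk is exactly the set of abundant positions. We may assume that $\Gamma$ is the stabiliser of $x$.

*We have $\Gamma\subset\Gamma_{[y]}$.* After a free braid, the free part of $y$ has the form $(w,\rho)$. Here $w$ contains every colour of $Z$ and all entries outside $Z$, and $\rho$ contains each colour of $Z$ more than $bM$ times. Let $\gamma\in\Gamma$. Then $y'=\gamma y$ governs $x$ and has the same bulk as $y$.

For $a\in Z$, some $b$ positions of colour $a$ in $y$ have a common colour $\varphi(a)$ in $y'$. All positions of colour $\varphi(a)$ in $y'$ form a good set. By Proposition 5.3(2) they all have colour $a$ in $y$. So $\varphi$ is injective, hence a permutation of $Z$, and $y'=\varphi(y)$ on the bulk.

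Now move a strand of colour $a$ from $\rho$ to the left, over the intermediate strands and under a position $p$ of $w$. The same argument applies to the new point, and it gives the same permutation $\varphi$. Hence
$$y'_p\triangleright\varphi(a)=\varphi(y_p\triangleright a).$$
So the second coordinate of $y'_p$ is the $\varphi$-conjugate of that of $y_p$. The automorphism of $Y_Z$ induced by $\varphi$ therefore takes $y$ to $y'$. It preserves $Y$, since both tuples generate $Y$. Thus $\gamma\in\Gamma_{[y]}$.

*We have $E(y,Z)\subset\Gamma$.* Conjugate $\Gamma$ so that $y$ has the form given by Corollary 3.3. At every point of $\Gamma_yx$, the positions of each colour of $Z$ form a good set. So $E(y,Z)$ acts trivially on this orbit.

Statement (1) follows from the description of the bulk. Statements (2) and (3) follow from Corollary 3.3. ∎

*Proof of Corollary 1.2.* Apply Theorem 1.3 with $\varepsilon=1/2$. We have $s=0$. The group $\Gamma$ preserves the partition of the strands by components of $Y$, and each part has more than one element. So $Y$ has one component. By Lemma 3.1(1), there are boundedly many possibilities for $Y$ and for the braid orbit of $y$.

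By Theorem 1.3, the group $\Gamma_y^{\mathrm{ab}}$ is a quotient of $\Gamma_w^{\mathrm{ab}}$, for a generating prefix $w$ of bounded length. We take this length large enough that $\Gamma_w^{\mathrm{ab}}$ has rank one, by [LL25]. Only finitely many $w$ occur. So the exponent sum on $\Gamma_y^{\mathrm{ab}}$ has a kernel of bounded order.

Put $V=\Gamma_{[y]}/[\Gamma_y,\Gamma_y]$. Since $[\Gamma_{[y]}:\Gamma_y]\le|Y|!$, the exponent sum $V\to\mathbb Z$ also has a kernel $V_0$ of bounded order. A subgroup of finite index in $V$ is determined by its intersection with $V_0$ and by a lift of the positive generator of its image in $\mathbb Z$. So $V$ has boundedly many subgroups of each index. This proves the first statement.

Finally, $[\Gamma_y,\Gamma_y]$ is perfect. Hence $H_1(\Gamma,\mathbb Z)$ is the abelianisation of a subgroup of finite index in $V$. It is isomorphic to $\mathbb Z\oplus A$ with $|A|\le|V_0|$. ∎

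## References

[Art47] E. Artin, *Braids and permutations*, Ann. of Math. 48 (1947), 643–649.

[EVW16] J. Ellenberg, A. Venkatesh and C. Westerland, *Homological stability for Hurwitz spaces and the Cohen–Lenstra conjecture over function fields*, Ann. of Math. 183 (2016), 729–786.

[FNST08] A. Ferman, T. Nowik, R. Schwartz and M. Teicher, *New permutation representations of the braid group*, arXiv:0811.4204.

[FV91] M. Fried and H. Völklein, *The inverse Galois problem and rational points on moduli spaces*, Math. Ann. 290 (1991), 771–800.

[GL69] E. A. Gorin and V. Ya. Lin, *Algebraic equations with continuous coefficients and some problems of the algebraic theory of braids*, Mat. Sb. 78 (1969), 579–610.

[Kol23] S. Kolay, *Smallest non-cyclic quotients of braid and mapping class groups*, Geom. Topol. 27 (2023); arXiv:2110.02162.

[LL25] A. Landesman and I. Levy, *The stable homology of Hurwitz modules and applications*, arXiv:2510.02068.

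[Lin04] V. Lin, *Braids and permutations*, arXiv:math/0404528.

[MP01] M. Mulazzani and R. Piergallini, *Lifting braids*, Rend. Istit. Mat. Univ. Trieste 32, suppl. 1 (2001).

[MS05] D. Matei and A. Suciu, *Counting homomorphisms onto finite solvable groups*, J. Algebra 286 (2005); arXiv:math/0405122.

[San25] T. Santens, *The leading constant in Malle's conjecture over function fields*, arXiv preprint, December 2025.

[Woo21] M. M. Wood, *An algebraic lifting invariant of Ellenberg, Venkatesh, and Westerland*, Res. Math. Sci. 8 (2021).
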